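\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{{\varepsilon}}
\def\vf{{\varphi}}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Sinai billiards and homology]{Periodic orbits of Sinai billiards in homology classes and closed orbits of the Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the periodic orbits of a Sinai billiard on the two-torus according to their homology class. For every table, with finite or infinite horizon, we prove a local limit theorem which is uniform in the class. In particular, the periodic Lorentz gas has asymptotically $Ce^{hT}/T^2$ closed orbits of length at most $T$, up to translation. We also find the proportion of orbits whose class lies in a given set.
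\end{abstract}

\maketitle

\section{Introduction}

Consider a nonempty, locally finite, $\Z^2$-periodic family of disjoint compact convex scatterers in the plane, with $C^3$ boundaries of positive curvature. A particle which moves among them with unit speed and elastic reflections is the \emph{periodic Lorentz gas}. Its projection to $\R^2/\Z^2$ is a \emph{Sinai billiard}. We do not assume that the horizon is finite, i.e., that the free flights have bounded length. By a \emph{periodic orbit} we mean an oriented prime closed trajectory $\gamma$ on the torus which has at least one collision and is nowhere tangent to a scatterer. Let $l_\gamma$ be its length and $\kappa(\gamma)\in\Z^2$ its homology class in the torus. For $E\subseteq\Z^2$ put
\[
\pi_E(T)=\#\{\gamma\mid l_\gamma\le T,\ \kappa(\gamma)\in E\},
\]
and write $\pi_\alpha(T)$ if $E=\{\alpha\}$ and $\pi(T)$ if $E=\Z^2$.

For closed geodesics on a compact hyperbolic surface of genus $g$, Phillips and Sarnak \cite{PS} showed that the analogue of $\pi_\alpha(T)$ is asymptotic to $(g-1)^ge^T/T^{g+1}$. In this paper we solve the corresponding problem for Sinai billiards. Given a positive definite $2\times2$ matrix $\Sigma$, let
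\[
g_T(\alpha)=\frac{e^{-\langle\alpha,\Sigma^{-1}\alpha\rangle/2T}}{2\pi T\sqrt{\det\Sigma}}.
\]

\begin{theorem}\label{main}
For every Sinai billiard there exist $h>0$ and a positive definite matrix $\Sigma$ such that
\[
\pi_\alpha(T)=\frac{e^{hT}}{hT}\Big(g_T(\alpha)+o(1/T)\Big),\qquad\text{as }T\to\infty,
\]
uniformly in $\alpha\in\Z^2$.
\end{theorem}

The orbits with $\kappa(\gamma)=0$ are those that close up in the plane. Hence:

\begin{corollary}
The number of periodic orbits of the Lorentz gas of length at most $T$, counted modulo $\Z^2$, is asymptotic to
\[
\frac{1}{2\pi h\sqrt{\det\Sigma}}\,\frac{e^{hT}}{T^2}.
\]
\end{corollary}

We say that $E$ has density $d(E)$ if the proportion of lattice points in the ellipse $\langle x,\Sigma^{-1}x\rangle\le\rho$ that belong to $E$ tends to $d(E)$ as $\rho\to\infty$.

\begin{theorem}\label{sets}
Uniformly in $E\subseteq\Z^2$ we have
\[
\frac{\pi_E(T)}{e^{hT}/hT}-\sum_{\alpha\in E}g_T(\alpha)\to0,\qquad\text{as }T\to\infty.
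\]
If $E$ has density $d(E)$, then $\pi_E(T)/\pi(T)\to d(E)$. In particular, the proportion of periodic orbits with primitive homology class tends to $6/\pi^2$.
\end{theorem}

\begin{remark}
The result of \cite{PS} was extended to variable negative curvature and to Anosov flows by Lalley \cite{La}, Pollicott \cite{Po}, and Katsuda and Sunada \cite{KS}. For closed geodesics, uniformity in the class is due to Sharp \cite{Sh}, and the statement about sets to Petridis and Risager \cite{PR}. These works rest on the Selberg trace formula or on a finite Markov coding. Open billiards without eclipse have such a coding \cite{Mo}. On the torus the scatterers shadow each other, and the resulting tangencies forbid itineraries of arbitrarily large length.
\end{remark}

\begin{remark}
Exponential upper and lower bounds for the total number of periodic orbits of a Sinai billiard go back to \cite{St,BSC,Ch91}, and were sharpened in \cite{BD,Bu}. For finite horizon, Baladi and Demers \cite{BD} constructed the measure of maximal entropy of the collision map under a sparse recurrence condition, which Climenhaga and Day \cite{CD} have removed. Baladi, Carrand and Demers \cite{BCD} treat the flow under a similar condition. In their setting our $h$, which is defined in Section \ref{words}, is the topological entropy of the flow. We know of no earlier asymptotic formula for $\pi_\alpha(T)$. The case $E=\Z^2$ of Theorem \ref{sets} says that $\pi(T)\sim e^{hT}/hT$. We need this to normalize, and prove it along the way.
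\end{remark}

\begin{remark}
Sz\'asz and Varj\'u \cite{SV1,SV2} proved local limit theorems for the displacement of a trajectory chosen according to the Liouville measure. When the horizon is infinite, that displacement has size $\sqrt{T\log T}$. Theorem \ref{main} shows that a typical periodic orbit has displacement of size $\sqrt T$ even then.
\end{remark}

\begin{remark}
As in \cite{PS,PR}, we isolate a homology class by integrating over characters, and we expand the leading eigenvalue of a twisted operator near the trivial character (see also \cite{RE}). The difficulty is to find the operator. We use one operator for each $m$, which checks itineraries only in windows of $2m+1$ flights. Section \ref{itin} shows that the resulting error is exponentially small in $m$. Sections \ref{join} and \ref{oper} show that the spectral gap is at least of order $1/m$. We then let $m$ be a small power of the period.

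Several ingredients adapt known ideas. Subshifts with few forbidden words were studied by Pavlov \cite{Pa}. Lemma \ref{complexity} is a version of the complexity bound of Bunimovich \cite[Lemma 5.2]{Ch01}. The use of long curves to bound partition sums comes from \cite{BD}. Proposition \ref{aperiodic} uses the classical relation between temporal distance and symplectic area.
\end{remark}

\section{Itineraries}\label{itin}

The letters $C,c$ denote positive constants which may change from line to line. They never depend on the window size $m$.

\subsection{Standard facts}
Let $M$ be the collision space, with the usual coordinates $(r,\vf)$. Here $r$ is arclength and $\vf\in(-\pi/2,\pi/2)$ is the angle with the normal. Let $F$ be the collision map and $\tau\ge\tau_{\min}>0$ the length of the flight. The probability measure $\mu$ proportional to $\cos\vf\,dr\,d\vf$ is invariant, and $\int\tau\,d\mu<\infty$. Time reversal $(r,\vf)\mapsto(r,-\vf)$ conjugates $F$ to $F^{-1}$. A curve is \emph{unstable} if its slope $d\vf/dr$ lies in a certain compact subinterval of $(0,\infty)$, and \emph{stable} if its time reversal is unstable. A flight is \emph{regular} if it is transversal at both ends and touches no scatterer in between.

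The following facts, valid for finite and infinite horizon, are found in \cite[Chapters 2 and 4, Theorems 5.52, 5.53 and 7.31]{CM}.

\smallskip
(B1) The initial points of regular flights form an open set. We denote its components by $D_a$, call the indices $a$ \emph{letters}, and put $R_a=F(D_a)$. The number of letters with a flight of length at most $\rho$ grows at most polynomially in $\rho$. The diameter of $R_a$ tends to zero as the length of the flights tends to infinity. The map $F$ extends to a homeomorphism $\ol{D_a}\to\ol{R_a}$. The boundary of $D_a$ consists of a bounded number of compact arcs. Each arc is stable or lies in $\{\vf=\pm\pi/2\}$, and its image is unstable or lies in $\{\vf=\pm\pi/2\}$.

\smallskip
(B2) All entries of $-DF$ are positive. There is $\lambda\in(0,1)$ such that $\norm{DF^nv}\ge c\lambda^{-n}\norm v$ for all tangent vectors with $dr\,d\vf\ge0$. With $\omega=\sin\vf\,dr$ we have $d\tau=\pm(F^*\omega-\omega)$, for a fixed choice of sign.

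\smallskip
(B3) (Growth lemma and equidistribution.) Let $\mathcal W$ consist of the subarcs of the unstable boundary arcs of the $R_a$, and of the smooth pieces of their forward images. These are unstable curves of uniformly bounded curvature. For $x\in W\in\mathcal W$ let $d_n(x)$ be the distance along $F^nW$ from $F^nx$ to the nearest end of its smooth piece. Every $W\in\mathcal W$ of length at least $\delta$ carries a probability measure $\nu_W$, namely normalized length on a homogeneous subarc, such that for all $\e>0$
\[
\nu_W(d_n<\e)\le C(\delta)\e\quad(n\ge0),\qquad \nu_W(d_n<\e)\le C_0\e\quad(n\ge n(\delta)),
\]
where $C_0$ does not depend on $\delta$. Moreover $F^n_*\nu_W\to\mu$ weakly, uniformly in such $W$.

\subsection{Bands}
We use two partial orders on $\R^2$. For $x=(r,\vf)$ and $y=(r',\vf')$ we write
\[
x\le y\ \text{ if }r\le r',\ \vf\le\vf',\qquad x\preceq y\ \text{ if }r\le r',\ \vf\ge\vf'.
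\]
Any two points are comparable in at least one of them, and time reversal exchanges the two. Let $[x,y]$ be the closed coordinate rectangle spanned by $x$ and $y$.

A nonempty bounded connected open set $B$ is a \emph{decreasing band} if it is convex for $\le$, i.e., $[x,y]\subset B$ whenever $x\le y$ are in $B$. \emph{Increasing bands} are defined in the same way with $\preceq$. An increasing band $A$ is closed under the coordinatewise maximum $\vee$ and minimum $\wedge$. Hence $\ol A$ has a largest and a smallest point for $\le$, which we call its \emph{corners}. The corners of a decreasing band are defined likewise with $\preceq$.

Let $X$ be a band or the closure of one, and let $x,y\in X$. Taking the coordinatewise median with $x$ and $y$ retracts $X$ onto $X\cap[x,y]$. So $X\cap[x,y]$ is connected, and it is path connected if $X$ is a band. It follows that every path in the closure of a band is a uniform limit of paths in the band.

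\begin{lemma}\label{bands}
Let $A\subseteq A'$ be increasing bands and $B\subseteq B'$ decreasing bands.
\begin{enumerate}
\item $A\cap B$ is connected, $\ol A$ is convex for $\preceq$, and $\ol B$ is convex for $\le$.
\item A point of $\ol B$ that is $\le$-comparable to no point of $B$ is a corner of $B$.
\item Suppose that $A\cap B=\emptyset$, while $A\cap B'$ and $A'\cap B$ are nonempty. Then a corner of $A$ lies in $\ol{A\cap B'}$, or a corner of $B$ lies in $\ol{A'\cap B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $x,y\in A\cap B$, then $[x,y]$ lies in one of the bands and meets the other in a connected set. Next let $x\le y$ be limits of points $x_n,y_n\in B$. If $[x,y]$ has interior, this interior lies in $B$. Otherwise $[x,y]$ is a segment, and it is the limit of the connected sets $B\cap[x_n,y_n]$. The claim for $\ol A$ is symmetric.

(ii) The band $B$ lies in the union of the two open $\preceq$-quadrants at the point, and therefore in one of them.

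(iii) Let $B^+$ and $B^-$ be the sets of points which are $\ge$, respectively $\le$, some point of $B$. They are open and $B^+\cap B^-=B$. Suppose that $A\subseteq B^+\cup B^-$. As $A$ is connected and misses $B$, it lies in one of these sets, say in $B^-$. Fix $x\in A\cap B'$. For $y\in A$ we have $x\le x\vee y\le z$ for some $z\in B$, so that $x\vee y\in A\cap B'$. Letting $y$ tend to the largest point of $\ol A$ gives the first alternative. In the same way the second alternative holds if every point of $B$ is $\preceq$-comparable to a point of $A$. In the remaining case some point of $A$ and some point of $B$ are comparable in neither order, which is impossible.
\end{proof}

We lift $r$ to the real line and fix lifts of the sets $D_a$ and $R_a$.

\begin{lemma}\label{letter}
$D_a$ is a decreasing band and $R_a$ is an increasing band.
\end{lemma}

\begin{proof}
Let the flights of $a$ go from the scatterer $O$ to the scatterer $O'$ in the plane. The rays from $\partial O$ through a given exterior point form a strictly decreasing curve running from $\vf=\pi/2$ to $\vf=-\pi/2$. So does each of the two families of rays tangent to $O'$. The set $X\supseteq D_a$ of rays that meet the interior of $O'$, ignoring all other scatterers, is the region between the last two curves. It is thus a decreasing band and a topological disc.

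Let $x\le z\le y$ be distinct, with $x,y\in D_a$. Then $z\in X$. Suppose that the ray of $z$ meets a point $q$ of another scatterer before $O'$. Among the rays in $X$ through $q$, consider the component containing $z$. It is a strictly decreasing crosscut of $X$ which misses $D_a$. The broken line from $x$ through $z$ to $y$ crosses it exactly once. So it separates $x$ from $y$ in $X$, which contradicts the connectedness of $D_a$. Hence $[x,y]\subset D_a$. The claim for $R_a$ follows by time reversal.
\end{proof}

\subsection{Words}\label{words}
We form a directed graph whose vertices are the letters. There is an edge from $a$ to $b$ for each deck translation $\sigma$ with $\sigma R_a\cap D_b\ne\emptyset$, and the number of such edges is bounded. A \emph{word} $w$ of length $|w|=n$ is a path through $n$ vertices. We write $w=uv$ if $w$ consists of $u$ and $v$ joined by an edge. We suppress the edge and its translation from the notation. Summing over the edge only affects constants.

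Let $B(w)$ be the set of initial points of the orbit segments that follow $w$, and $A(w)$ the set of their final points. We call $w$ \emph{admissible} if these sets are nonempty. Thus $uv$ is admissible if and only if $A(u)\cap B(v)\ne\emptyset$. Distinct words of equal length have disjoint sets $B$ if their first letters agree, and disjoint sets $A$ if their last letters agree.

By (B2) and Lemma \ref{letter}, $F$ reverses $\le$ on $D_a$. Since $B(av)=F^{-1}(R_a\cap B(v))$, induction and Lemma \ref{bands}(i) show that $B(w)$ is a decreasing band for admissible $w$. By time reversal $A(w)$ is an increasing band.

If $x_0,\dots,x_n$ and $y_0,\dots,y_n$ follow the same word, then
\begin{equation}\label{dist}
|x_j-y_j|\le C\lambda^{\min(j,n-j)}.
\end{equation}
Indeed, if $x_j,y_j$ are $\le$-comparable, the segment between them follows the rest of the word. Its last image is a monotone curve and has bounded length, so (B2) applies. The other case is symmetric.

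Let $\ell(w)$ be the infimum of the lengths of the trajectories following $w$. The length of a flight is a Lipschitz function of its endpoints, so \eqref{dist} gives $0\le\ell(uv)-\ell(u)-\ell(v)\le C$. For $s>0$ put
\[
Z_n(s)=\sum_{|w|=n}e^{-s\ell(w)},\qquad P(s)=\lim_{n\to\infty}\frac1n\log Z_n(s),
\]
where the sum is over admissible words. The sums are finite by (B1) and submultiplicative up to a constant. The vertical sections of $B(w)$ have length $O(\lambda^n)$, and the sets $B(w)$ with $\ell(w)\le2n\int\tau\,d\mu$ cover half of the measure. Hence $Z_n(s)\ge c\lambda^{-n}e^{-Csn}$. So $P$ is a finite convex function, positive near $0$, and it decreases strictly to $-\infty$. \emph{We define $h$ by $P(h)=0$.}

We call $p(w)=e^{-h\ell(w)}$ the \emph{weight} of $w$, and write $Z_n=Z_n(h)$, $Z_0=1$. Submultiplicativity gives
\begin{equation}\label{subexp}
c\le Z_n\le e^{o(n)}.
\end{equation}

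\begin{lemma}\label{complexity}
For every point $x$, the words $w$ of length $n$ with $x\in\ol{B(w)}$ have total weight at most $Ce^{-cn}$. The same holds for $\ol{A(w)}$.
\end{lemma}

\begin{proof}
As $\ell(w)\ge n\tau_{\min}$, it is enough to bound the number of such words with $\ell(w)\le\rho$ by a polynomial in $\rho$. Choose orbits $y^k_0,\dots,y^k_n$ following $w$, with $y_0^k\to x$. We may assume that $y^k_j\to x_j$, and that $y_j^k-x_j$ lies in an open quadrant which depends only on $j$. The limit of these orbits is the billiard trajectory of $x$, continued straight through tangencies. So each $x_j$ is one of the $O(\rho)$ collisions or tangencies on a known trajectory.

Call $j$ \emph{forward} if $y_j^k$ and $x_j$ are $\le$-comparable, and \emph{backward} otherwise. If $j$ is forward, the part $v$ of $w$ after time $j$ is determined by $x_j$, the quadrant, and the first letter of $v$. To see this, let $\tilde v$ have the same data, with points $\tilde y^k_j$. For suitable $k$ and $l$ the point $\tilde y_j^k$ lies between $y_j^l$ and $y_j^1$ in the order $\le$. So it lies in $B(v)$, and $\tilde v=v$. In the same way a backward index determines the part before it.

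Now either $0$ is forward, or $n$ is backward, or some $j$ is backward and $j+1$ is forward. In each case $w$ is determined by $j$, at most two points and quadrants, and at most three letters with the edges between them. The number of choices is polynomial in $\rho$.
\end{proof}

\subsection{Detecting admissible words}
A finite or infinite word is \emph{$m$-admissible} if all its subwords of length at most $2m+1$ are admissible. An admissible word $uav$, where $a$ is a letter and $|u|=|v|=m$, is an \emph{$m$-defect} if one of the following holds:
\begin{enumerate}
\item[(D1)] a corner of $A(u)$ lies in $\ol{B(av)}$, or a corner of $B(v)$ lies in $\ol{A(ua)}$;
\item[(D2)] for some sequence of orbits following $uav$, the initial points of the middle flights converge to a point of $\partial D_a$.
\end{enumerate}

\begin{proposition}\label{defects}
\leavevmode
\begin{enumerate}
\item The total weight of the $m$-defects is $O(e^{-cm})$.
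\item A finite $m$-admissible word which contains no $m$-defect is admissible.
\item An $m$-admissible bi-infinite word of period $N$ which contains no $m$-defect is the itinerary of exactly one point $x$. All flights of $x$ are regular, and $F^Nx=x$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) A band has two corners. By Lemma \ref{complexity}, the words satisfying (D1) therefore have weight at most $CZ_me^{-cm}$. For (D2), fix $a$ and a boundary arc $\Gamma$ of $D_a$. The arc $\Gamma$ is totally ordered by $\preceq$, and $F\Gamma$ is totally ordered by $\le$. By Lemma \ref{bands}(i) the sets
\[
\Gamma\cap\ol{A(u)}\qquad\text{and}\qquad\Gamma\cap F^{-1}\ol{B(v)}
\]
are closed intervals in $\Gamma$. If (D2) holds, they intersect for some $\Gamma$, and then an endpoint of one lies in the other. Lemma \ref{complexity}, applied to these endpoints, bounds the weight by $CZ_1Z_me^{-cm}$. We conclude by \eqref{subexp}.

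(ii) Suppose not, and let $a_1\cdots a_n$ be a shortest inadmissible subword. Then $n\ge2m+2$. With $j=\lfloor n/2\rfloor$ we apply Lemma \ref{bands}(iii) to
\begin{align*}
A&=A(a_1\cdots a_j),& B&=B(a_{j+1}\cdots a_n),\\
A'&=A(a_2\cdots a_j),& B'&=B(a_{j+1}\cdots a_{n-1}).
\end{align*}
The two alternatives are treated in the same way, so assume the first. Then there are orbits following $a_1\cdots a_{n-1}$ which converge to a sequence $x_0,\dots,x_{n-1}$, where $x_j$ is a corner of $A$.

For $m<i\le j$ the word $a_{i-m}\cdots a_{i+m}$ lies within $a_1\cdots a_{n-1}$ and fails (D2). Hence $x_m$ lies in the open set $B(a_{m+1}\cdots a_j)$. On this set $F^{j-m}$ is injective, preserves or reverses $\le$, and maps points of $X=\ol{A(a_1\cdots a_m)}$ into $\ol A$. Suppose that $x_m$ is not a corner of $X$. The intersection of $X$ with the rectangle spanned by $x_m$ and either corner is connected. So $X$ contains other points $\ge x_m$ and other points $\le x_m$, arbitrarily close to $x_m$. Their images show that $x_j$ is not a corner of $A$, which is false. Therefore $x_m$ is a corner, and $a_1\cdots a_{2m+1}$ satisfies (D1). This is a contradiction.

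(iii) By (ii) all finite subwords are admissible. By \eqref{dist}, orbits following longer and longer central subwords converge. Since (D2) never holds, every limiting flight lies in its open set $D_a$. By \eqref{dist} the limit is the only orbit with this itinerary, so it has period $N$.
\end{proof}

\section{Joining words}\label{join}

An admissible word $w$ is \emph{$\delta$-good} if $\ol{A(w)}$ contains a curve from $\mathcal W$ of length at least $\delta$, and $\ol{B(w)}$ contains the time reversal of such a curve. Put $Z_n^*=\max_{j\le n}Z_j$.

\begin{lemma}\label{good}
For every $\eta>0$ there is $\delta>0$ such that, for all large $n$, the admissible words of length $n$ which are not $\delta$-good have total weight at most $\eta Z_n^*$.
\end{lemma}

\begin{proof}
By symmetry we only consider the condition on $A(w)$. Fix a large $k$. Write $w=uav$, where $a$ is a letter and $av$ is the shortest suffix with $A(av)=A(w)$. The word $w$ is determined by $av$ and $n$. Hence the words with $|u|\ge k$ have weight at most $Ce^{-ck}Z_n^*$.

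Now let $|u|<k$, and write $v=v'v''$ with $|v''|=k$. Since $A(av)\ne A(v)$, the connected set $B(v)$ meets both $R_a$ and its complement. So it meets an unstable boundary arc $\Gamma$ of $R_a$. By convexity $\Gamma\cap B(v)$ is an arc, and its image $W\in\mathcal W$ under $F^{|v|}$ lies in $\ol{A(w)}$. We bound the weight of the words for which $W$ is shorter than $\delta$.

Let $V\subset\ol{A(av')}$ be the closure of $F^{|v'|}(\Gamma\cap B(v'))$. Given the prefix $uav'$ there are $O(k)$ possibilities for $V$. By Lemma \ref{complexity}, the words for which $\ol{B(v'')}$ contains an endpoint of $V$ have weight at most $Cke^{-ck}Z_n^*$. We fix $k$ so that both bounds obtained so far are small compared with $\eta Z^*_n$. Since $Z_k<\infty$, we may also restrict $v''$ to a finite set, at a similarly small cost.

For the remaining words $V\cap B(v'')$ is an open arc with image $W$, and its endpoints $x\le y$ are not in $B(v'')$. By convexity, no point of $B(v'')$ is $\le x$ or $\ge y$. If $W$ is shorter than $\delta$, then $|x-y|\le C\delta$. As $\delta\to0$, any limit of such pairs is a corner of $B(v'')$, by Lemma \ref{bands}(ii). So, given $\e>0$, for small $\delta$ the set $\ol{A(av')}$ comes within $\e$ of a fixed finite set.

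Fix a large $j$. By Lemma \ref{complexity} and the finiteness of $Z_j$, for small $\e$ the words of length $j$ whose set $\ol A$ comes within $\e$ of this finite set have weight at most $C'e^{-cj}$. Here $C'$ does not depend on $j$. The last $j$ letters of $av'$ form such a word. The remaining words therefore have weight at most $CC'Z_ke^{-cj}Z_n^*$, which is small if $j$ is large.
\end{proof}

Choose a lift to the plane of each scatterer of the torus. A flight in $D_a$ which starts on a chosen lift ends on the translate of a chosen lift by a vector $\kappa(a)\in\Z^2$. We extend $\kappa$ additively to words. On a periodic orbit this gives the homology class.

\begin{lemma}\label{glue}
Let $\delta>0$ and let $q\ge1$ be an integer. For every sufficiently large $n$ there is $\rho$ with the following property. For all $\delta$-good words $u,v$ and every class in $(\Z/q\Z)^2$ there is an admissible word $uwv$ with $|w|=2n$, $\ell(w)\le\rho$, and $\kappa(w)$ in that class.
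\end{lemma}

\begin{proof}
First let $q=1$. Let $W\subset\ol{A(u)}$ and $W'\subset\ol{B(v)}$ be curves as in the definition, and fix $\e_0$ with $C_0\e_0\le1/400$. Cut $M$ into finitely many rectangular boxes of diameter at most $\e$. Take $\e$ small compared with $\e_0$. If an unstable and a stable curve both extend for length $\e_0$ on either side of points at distance $O(\e)$ from each other, then they cross transversally within $O(\e)$ of those points.

Say that $W$ \emph{reaches} a box if the box contains a point $F^nx$ such that $x\in W$, $d_n(x)\ge\e_0$, and the first $n$ flights of $x$ have total length at most $\rho/2$. Just after a flight in $D_a$, the distance $d_j(x)$ is at most twice the diameter of $R_a$. So, by (B1) and (B3), the last condition fails on a set of $\nu_W$-measure at most $1/400$ if $\rho$ is large in terms of $n$ and $\delta$. For large $n$, the measure $F^n_*\nu_W$ gives each box at least half of its $\mu$-measure. Hence the boxes not reached by $W$ have $\mu$-measure at most $1/100$. The same holds for $W'$ and $F^{-n}$.

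Some box is therefore reached by both curves. This gives words $w',w''$ of length $n$, an unstable curve in $\ol{A(uw')}$, and a stable curve in $\ol{B(w''v)}$, which cross. We approximate the two curves by paths in the open bands. These paths intersect near the crossing, so $uw'w''v$ is admissible. Increasing $\rho$ by a constant, we have $\ell(w'w'')\le\rho$.

For general $q$ we apply this argument to the Sinai billiard on $\R^2/q\Z^2$. The class of $\kappa(w)$ is prescribed by the choice of lifts of $W$ and $W'$.
\end{proof}

\begin{corollary}\label{bounded}
The sequence $Z_n$ is bounded.
\end{corollary}

\begin{proof}
Suppose not. If $n$ is large and $Z_n=Z_n^*$, then the good words carry half of $Z_n$, by Lemma \ref{good}. Joining them in pairs gives $Z_{2n+n_1}\ge c_0Z_n^2$, with fixed $n_1$ and $c_0>0$. Hence $Z^*_{2n+n_1}\ge c_0(Z_n^*)^2$ for all large $n$. Iterating from an $n$ with $c_0Z_n^*\ge2$ contradicts \eqref{subexp}.
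\end{proof}

We next replace the length by a function of finite range. For each admissible word $w$ of odd length, fix an orbit that follows it, and let $\tau(w)$ be the length of its middle flight. For an $m$-admissible word $w=a_1\cdots a_n$ put
\[
\ell_m(w)=\sum_{i=1}^n\tau(a_{i-k_i}\cdots a_{i+k_i}),\qquad k_i=\min(m,i-1,n-i),
\]
and $\Phi_m(w)=(\ell_m(w),\kappa(w))\in\R\times\Z^2$. By \eqref{dist},
\begin{equation}\label{additive}
\ell_m(uv)=\ell_m(u)+\ell_m(v)+O(1),\qquad \ell_m(w)=\ell(w)+O(1+|w|\lambda^m),
\end{equation}
the latter for admissible $w$. The characters of $\R\times\Z^2$ are indexed by $\xi=(t,\theta)\in\R\times(\R/2\pi\Z)^2$. Let $|\xi|$ denote the distance to $0$.

\begin{proposition}\label{aperiodic}
Given $\delta>0$ and $\xi_0$, there are $n,\rho,c_0>0$ and a neighbourhood $U$ of $\xi_0$ such that the following holds for all large $m$. For $\xi\in U$ and $\delta$-good words $u,v$ of length $2m$, there are admissible words $uwv$ and $u\tilde wv$ with $|w|=|\tilde w|=2n$ and $\ell(w),\ell(\tilde w)\le\rho$, for which
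\begin{equation}\label{phases}
\big|e^{i\xi\cdot\Phi_m(uwv)}-e^{i\xi\cdot\Phi_m(u\tilde wv)}\big|\ge c_0|\xi|.
\end{equation}
\end{proposition}

\begin{proof}
Write $\xi_0=(t_0,\theta_0)$. We first detect $t$. In the proof of Lemma \ref{glue}, arrange the boxes in $3\times3$ blocks, such that the nine boxes in a block have equal measure. As $18/100<1$, there is a block all of whose boxes are reached by both $W$ and $W'$.

Take pieces $U_1,U_2$ of $F^nW$ through its upper left and lower right boxes, and pieces $S_1,S_2$ of $F^{-n}W'$ through its upper right and lower left boxes. They bound a quadrilateral which contains the central box. Its area $J=\iint\cos\vf\,dr\,d\vf$ satisfies $J_0\le J\le C\e^2$, where $J_0>0$ depends only on the boxes. The vertex $z_{ij}=U_i\cap S_j$ is a limit of orbits following an admissible word $uw_i'w_j''v$.

Let $\Delta$ denote the alternating sum $\sum_{i,j}(-1)^{i+j}$ over these four words or points. Clearly $\Delta\kappa=0$. We claim that
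\begin{equation}\label{area}
\Delta\ell_m=\pm J+O(\lambda^n+n\lambda^m).
\end{equation}
Consider a position in $u$ at distance $d$ from its end. The words with equal $i$ agree within distance $n+d$ of it, so it contributes $O(\lambda^{n+d})$. The same holds in $v$. The $2n$ middle positions contribute $\Delta(\tau^++\tau^-)+O(n\lambda^m)$, where
\[
\tau^+=\sum_{k=0}^{n-1}\tau\circ F^k,\qquad\tau^-=\sum_{k=1}^n\tau\circ F^{-k}.
\]
By (B2), up to a common sign, $d\tau^+=(F^n)^*\omega-\omega$ and $d\tau^-=\omega-(F^{-n})^*\omega$. We integrate the first form along the stable sides and the second along the unstable sides. The images of these sides under $F^n$ and $F^{-n}$ respectively have length $O(\lambda^n)$. So $\Delta(\tau^++\tau^-)=\pm\oint\omega+O(\lambda^n)$, and \eqref{area} follows from Stokes' theorem.

Choose $\e$ small in terms of $t_0$, then $n$ large, and then $m$ large. We get $J_0/2\le|\Delta\ell_m|\le1/(|t_0|+1)$. Hence, for $|t|\le|t_0|+1$, two of the four words make the left side of \eqref{phases} at least $c|t|$.

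To detect $\theta$, let $q$ be the order of $\theta_0$ if this is finite and greater than $1$, and let $q=2$ otherwise. Lemma \ref{glue}, with the same large $n$, gives connecting words $w_0,w_1,w_2$ such that the vectors $e_i=\kappa(w_i)-\kappa(w_0)$, $i=1,2$, are congruent modulo $q$ to the standard basis. They are linearly independent and range over a finite set. If $\theta_0\neq0$, then $e^{i\theta_0\cdot e_i}\ne1$ for some $i$, by the choice of $q$. So in all cases $\max_i|e^{i\theta\cdot e_i}-1|\ge c|\theta|$ for $\theta$ near $\theta_0$. By \eqref{additive}, one of these pairs makes the left side of \eqref{phases} at least $c|\theta|-C|t|$. Finally, $\max(c|t|,\,c|\theta|-C|t|)\ge c_0|\xi|$.
\end{proof}

\section{Twisted transfer operators}\label{oper}

\subsection{The operators}
Let $m$ be large, and let $\Omega$ be the set of admissible words of length $2m$. On $\ell^\infty(\Omega)$ we define $L_\xi$ by the case $n=1$ of
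\begin{equation}\label{L}
L_\xi^nf(u)=\sum_w e^{-h(\ell_m(w)-\ell_m(u))+i\xi\cdot(\Phi_m(w)-\Phi_m(u))}f(w^+).
\end{equation}
Here $w$ runs over the $m$-admissible words of length $2m+n$ that begin with $u$, and $w^+$ is the suffix of length $2m$. Appending a letter $a$ changes $\ell_m$ by an amount $\ell(a)+O(1)$ which depends only on the last $2m+1$ letters. Hence \eqref{L} holds for all $n$. By (B1), $L_\xi$ is also holomorphic for complex $\xi$ with $|\xi|\le c$, and there $\norm{L_\xi-L}\le C|\xi|$, where $L=L_0$. We write $L^n_\xi(u,v)$ for the matrix entries.

Let $Y_n=\sum e^{-h\ell_m(w)}$, summed over the $m$-admissible words of length $n$, and $Y_0=1$. Such a word is admissible or contains a defect. By Proposition \ref{defects}, Corollary \ref{bounded} and \eqref{additive},
\[
Y_n\le C+Cne^{-cm}\max_{j<n}Y_j^2\qquad(n\le\lambda^{-m}).
\]
By induction $Y_n\le C$ for $n\le e^{c_1m}$, with some $c_1>0$. In this range we obtain
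\begin{equation}\label{kernel}
\norm{L^n}\le C,\qquad\text{and}\qquad L^n(u,v)\le Cp(v)\quad\text{if }n\ge2m.
\end{equation}
On the other hand, \eqref{subexp} and \eqref{additive} give $\norm{L^n}\ge cY_{n+2m}\ge ce^{-Cn\lambda^m}$ for all $n$. So the spectral radius of $L$ is
\[
\Lambda=1+O(e^{-cm}).
\]

By \eqref{kernel}, $L^{2m}$ is compact on $\ell^\infty(\Omega)$, and its transpose is compact on $\ell^1(\Omega)$. The Krein--Rutman theorem gives a nonzero bounded $f_0\ge0$ and a probability measure $\nu$ on $\Omega$ with $Lf_0=\Lambda f_0$ and $\nu L=\Lambda\nu$.

\begin{proposition}\label{gap}
We can normalize $f_0$ so that $\nu(f_0)=1$ and $\norm{f_0}_\infty\le C$. For all $n\ge0$ the following hold.
\begin{enumerate}
\item $\norm{L^nf-\Lambda^n\nu(f)f_0}_\infty\le C\Lambda^ne^{-cn/m}\norm f_\infty$.
\item For every $t_1$ there are $C,c$ such that, for large $m$ and real $\xi\ne0$ with $|t|\le t_1$,
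\[
\norm{L_\xi^n}\le C|\xi|^{-2}\Lambda^ne^{-c|\xi|^2n/m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We combine a Doeblin--Fortet inequality with a minorization, using a weighted norm in the manner of \cite{HM}. Put $\norm f_\nu=\nu(|f|)$, and let $G\subseteq\Omega$ be the set of $\delta$-good words. By \eqref{kernel}, $\nu(v)\le Cp(v)$. By Lemma \ref{good} and Corollary \ref{bounded}, both $p(\Omega\setminus G)$ and $\nu(\Omega\setminus G)$ are as small as we like if $\delta$ is small and $m$ is large. Lemma \ref{glue} gives $n$, depending only on $\delta$, such that
\begin{equation}\label{minor}
L^{2m+2n}(u,v)\ge c(\delta)p(v)\qquad(u,v\in G).
\end{equation}
In particular $\nu(v)\ge c'(\delta)p(v)$ on $G$.

Let $Q=\Lambda^{-k}L_\xi^k$, where $\xi$ is real and $2m\le k\le3m$. We split the following sum according to $G$, with one fixed small $\delta$, and get
\begin{equation}\label{DF}
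\norm{Qf}_\infty\le C\sum_vp(v)|f(v)|\le\tfrac12\norm f_\infty+K\norm f_\nu.
\end{equation}
Here $K\ge1$ is independent of $m$, $k$ and $\xi$. Taking $\xi=0$ and $f=f_0$ proves the claim about $f_0$.

Now choose a smaller $\delta$, for which $\nu(\Omega\setminus G)\le\eta:=1/(16K)$. For (i), take $\xi=0$, $k=2m+2n$ as in \eqref{minor}, and $\nu(f)=0$. We can subtract a fixed positive multiple of $1_G(u)1_G(v)\nu(v)$ from $Q(u,v)$ and keep it nonnegative. Hence, for a constant $\beta\in(0,1/2]$,
\[
\norm{Qf}_\nu\le\norm f_\nu-\beta\nu(|f|1_G)+\beta|\nu(f1_G)|.
\]
Since $\nu(f)=0$, this implies
\begin{equation}\label{contr}
\norm{Qf}_\nu\le(1-\beta)\norm f_\nu+2\beta\eta\norm f_\infty.
\end{equation}

For (ii), by compactness we may restrict $\xi$ to a set $U$ from Proposition \ref{aperiodic}. Take $k=2m+2n$ with the corresponding $n$. For $u,v\in G$, the two words in \eqref{phases} each contribute a term of size at least $cp(v)$ to $L_\xi^k(u,v)$. Therefore
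\[
|L_\xi^k(u,v)|\le L^k(u,v)-c|\xi|^2\nu(v)\qquad(u,v\in G).
\]
This gives \eqref{contr} for all $f$, with $\beta=c|\xi|^2\le1/2$.

In both cases \eqref{DF} and \eqref{contr} show that $Q$ contracts the norm $\norm f_\nu+\frac{\beta}{2K}\norm f_\infty$ by the factor $1-\beta/2$. In the first case this holds on the invariant subspace $\nu(f)=0$. We iterate, and bound the remaining powers by \eqref{kernel}.
\end{proof}

\subsection{The leading eigenvalue}
By Proposition \ref{gap}(i), for some $c_2>0$ the resolvent of $L$ is $O(m)$ on the set
\[
\{z\mid |z|\ge1-2c_2/m,\ |z-1|\ge c_2/m\}.
\]
The same is then true of $L_\xi$ for complex $\xi$ with $|\xi|\le c_3/m$, if $c_3$ is small. So $L_\xi$ has a single, simple eigenvalue $e^{\psi_m(\xi)}$ in $|z-1|<c_2/m$. If $\Pi_\xi$ is its spectral projection, then
\[
L_\xi^n=e^{n\psi_m(\xi)}\Pi_\xi+O(me^{-cn/m}).
\]
The function $\psi_m$ is holomorphic and $O(1/m)$. By Cauchy's estimates, its first derivatives are $O(1)$ and its third derivatives are $O(m^2)$ for $|\xi|\le c_3/2m$.

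Let $\tr$ denote the sum of the diagonal entries. For real $\xi$ and a bounded matrix $X$, \eqref{kernel} gives $|\tr(L_\xi^{2m}X)|\le C\norm X$. This remains true for complex $|\xi|\le c_3/m$, because $Z_{2m}(h-C/m)$ is bounded, by H\"older's inequality between $s=h$ and $s=h/2$. For $N\ge2m$ we conclude that
\begin{align}
\tr L_\xi^N&=e^{N\psi_m(\xi)}+O(me^{-cN/m})&&(\xi\text{ complex},\ |\xi|\le c_3/m),\label{tr1}\\
\tr L_\xi^N&=O\big(|\xi|^{-2}\Lambda^Ne^{-c|\xi|^2N/m}\big)&&(\xi\ne0\text{ real},\ |t|\le t_1).\label{tr2}
\end{align}

\subsection{An approximate trace formula}
Let $\Fix_N$ be the set of points with $F^Nx=x$ all of whose flights are regular. Let $l(x)$ and $\kappa(x)$ be the length and homology class of these $N$ flights, and put
\[
S_N(\xi)=\sum_{x\in\Fix_N}e^{-hl(x)+i\xi\cdot(l(x),\kappa(x))}.
\]
By \eqref{L}, $\tr L_\xi^N$ is the analogous sum over all $m$-admissible bi-infinite words $(a_i)$ of period $N$, with $l$ replaced by $\sum_{i=1}^N\tau(a_{i-m}\cdots a_{i+m})$.

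Distinct points of $\Fix_N$ give distinct such words, and by \eqref{dist} the two lengths differ by $O(N\lambda^m)$. By Proposition \ref{defects} all other words contain a defect, so they contribute $O(Ne^{-cm}Y_{N-2m-1})$. Hence, for real $\xi$ with $|t|\le t_1$,
\begin{equation}\label{trace}
S_N(\xi)=\tr L_\xi^N+O(Ne^{-cm})\qquad(2m<N\le e^{c_1m}).
\end{equation}

\begin{proposition}\label{gauss}
There exist $\bar\tau,\sigma>0$ and a positive definite matrix $\Sigma$ with the following properties. Put
\[
\psi(\xi)=i\bar\tau t-\tfrac12\sigma^2t^2-\tfrac12\bar\tau\langle\theta,\Sigma\theta\rangle.
\]
Then, for every $t_1$, all large $N$, and real $\xi$ with $|t|\le t_1$:
\begin{enumerate}
\item $S_N(\xi)=e^{N\psi(\xi)}(1+O(N^{-1/10}))+O(N^{-10})$ if $|\xi|\le N^{-2/5}$.
\item $S_N(\xi)=O(N^{-10})$ if $|\xi|>N^{-2/5}$.
\item $\sum_{x\in\Fix_N}e^{-hl(x)}e^{|l(x)-N\bar\tau|/\sqrt N}\le C$.
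\end{enumerate}
\end{proposition}

\begin{proof}
The left side of \eqref{trace} does not depend on $m$. Let $\xi$ be real with $|\xi|\le m^{-2}$, and let $N$ be $m^2$ or $m^2+1$. By \eqref{tr1} and \eqref{trace},
\[
e^{N\psi_m(\xi)}=e^{N\psi_{m+1}(\xi)}+O(e^{-cm}),
\]
and both sides are bounded above and below in absolute value. Dividing the two relations gives $\psi_m(\xi)-\psi_{m+1}(\xi)=O(e^{-c_4m})$.

We use this on the ball of radius $e^{-c_4m/3}$, together with the bound on third derivatives. It shows that the second order Taylor polynomials of $\psi_m$ and $\psi_{m+1}$ at $0$ have coefficients differing by $O(m^2e^{-c_4m/3})$. So these polynomials converge exponentially fast. We have $\psi_m(0)=\log\Lambda\to0$, and $\psi_m(-\xi)=\ol{\psi_m(\xi)}$ for real $\xi$. The limit therefore has the form $\psi(\xi)=ib\cdot\xi-\frac12\xi\cdot H\xi$, with $b$ and $H$ real, and
\begin{equation}\label{taylor}
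\psi_m(\xi)=\psi(\xi)+O(e^{-cm}+m^2|\xi|^3)\qquad(|\xi|\le c_3/2m).
\end{equation}
Proposition \ref{gap}(ii) gives $\Re\psi_m(\xi)\le\psi_m(0)-c|\xi|^2/m$ for small real $\xi$. Hence $H\ge(c/m-Ce^{-cm})I$ for all large $m$, so $H$ is positive definite.

Now take $m=\lfloor N^{1/20}\rfloor$, and let $\bar\tau$ be the first coordinate of $b$. Statement (i) follows from \eqref{tr1}, \eqref{trace} and \eqref{taylor}. Statement (ii) follows from \eqref{tr2} and \eqref{trace}. For (iii) take $\xi=(\mp iN^{-1/2},0)$. All terms of the trace are then positive, so \eqref{tr1} and \eqref{taylor} give
\[
\sum_{x\in\Fix_N}e^{-hl(x)\pm l(x)/\sqrt N}\le C\tr L_\xi^N\le Ce^{\pm\bar\tau\sqrt N}.
\]

It remains to find the form of $b$ and $H$. Give $x\in\Fix_N$ the mass $e^{-hl(x)}$. By (i), the distribution of $((l,\kappa)-Nb)/\sqrt N$ tends to the centred Gaussian with covariance $H$. Time reversal preserves $l$ and changes the sign of $\kappa$. So $b=(\bar\tau,0,0)$, and $H$ has no entries linking $t$ with $\theta$. Finally $\bar\tau\ge\tau_{\min}>0$, because $l\ge N\tau_{\min}$. We define $\sigma^2$ and $\bar\tau\Sigma$ to be the two diagonal blocks of $H$.
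\end{proof}

\section{Counting periodic orbits}

\subsection{Orbits in a given homology class}

\begin{lemma}\label{smooth}
Let $\chi$ be a Riemann integrable function on $\R$ with compact support. As $T\to\infty$ we have, uniformly in $\alpha$,
\begin{align}
\sum_{\kappa(\gamma)=\alpha}e^{-hl_\gamma}\chi(l_\gamma-T)&=\frac{g_T(\alpha)}{T}\int\chi+o(T^{-2}),\label{loc}\\
\sum_{\gamma}e^{-hl_\gamma}\chi(l_\gamma-T)&=\frac1T\int\chi+o(T^{-1}).\label{glob}
\end{align}
\end{lemma}

\begin{proof}
We have $S_N(0)\le CZ_N\le C$, and an orbit of length at most $T$ has at most $T/\tau_{\min}$ collisions. Hence
\begin{equation}\label{crude}
\pi(T)=O(Te^{hT}).
\end{equation}
It follows that the left side of \eqref{loc} equals
\begin{equation}\label{byN}
\sum_{N}\frac1N\sum_{\substack{x\in\Fix_N\\ \kappa(x)=\alpha}}e^{-hl(x)}\chi(l(x)-T)
\end{equation}
up to the exponentially small contribution of repeated orbits. Only $N=O(T)$ occur in \eqref{byN}.

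Let $I_T$ be the set of $N$ with $|N\bar\tau-T|\le T^{11/20}$. The terms with $N\notin I_T$ contribute $O(Te^{-cT^{1/20}})$. For large $N$ this follows from Proposition \ref{gauss}(iii), and for bounded $N$ from $Z_N(h/2)<\infty$.

In the sum over $I_T$ we bound $\chi$ from above and below by Schwartz functions with compactly supported Fourier transform, whose integrals are arbitrarily close to $\int\chi$. So we may assume that $\chi$ is itself such a function. Write $\hat\chi(t)=\int\chi(x)e^{-itx}dx$. By Fourier inversion and the orthogonality of characters, the inner sum in \eqref{byN} is
\[
\frac1{(2\pi)^3}\int_\R\int_{[-\pi,\pi]^2}\hat\chi(t)e^{-itT-i\theta\cdot\alpha}S_N(t,\theta)\,d\theta\,dt.
\]
By Proposition \ref{gauss}(i) and (ii) this equals
\[
\frac{e^{-(T-N\bar\tau)^2/2\sigma^2N}}{\sqrt{2\pi\sigma^2N}}\,g_{N\bar\tau}(\alpha)\int\chi+O(N^{-3/2-1/10}),
\]
uniformly in $T$ and $\alpha$.

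We divide by $N$ and sum over $I_T$. The errors add up to $O(T^{-2-1/20})$. On $I_T$ we have $1/N\sim\bar\tau/T$ and $g_{N\bar\tau}(\alpha)=g_T(\alpha)+o(1/T)$, uniformly in $\alpha$. The first factors form a Riemann sum which tends to $1/\bar\tau$. This proves \eqref{loc}.

For \eqref{glob} we set $\theta=0$ instead of integrating over $\theta$. The error for each $N$ is then $O(N^{-1/2-1/10})$, and the total error is $O(T^{-1-1/20})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $k>0$ and apply \eqref{loc} to $\chi(x)=e^{hx}1_{(-k,0]}(x)$. We get
\[
\pi_\alpha(T)-\pi_\alpha(T-k)=\frac{e^{hT}}{hT}\Big((1-e^{-hk})g_T(\alpha)+o(1/T)\Big).
\]
Applying \eqref{loc} on unit intervals between $T/2$ and $T-k$, and \eqref{crude} below $T/2$, we find that $\pi_\alpha(T-k)\le Ce^{-hk}e^{hT}/T^2$ for large $T$. Here $C$ is independent of $k$ and $\alpha$. The theorem follows on letting $k\to\infty$.
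\end{proof}

\subsection{Orbits with homology in a given set}

\begin{proof}[Proof of Theorem \ref{sets}]
The last argument, with \eqref{glob} in place of \eqref{loc}, gives $\pi(T)\sim e^{hT}/hT$. Put $\tilde g_T(\alpha)=hTe^{-hT}\pi_\alpha(T)$. Then both $\sum_\alpha\tilde g_T(\alpha)$ and the Riemann sum $\sum_\alpha g_T(\alpha)$ tend to $1$. For fixed $k$, Theorem \ref{main} gives
\[
\sum_{|\alpha|\le k\sqrt T}|\tilde g_T(\alpha)-g_T(\alpha)|\to0.
\]
For large $k$ this range carries nearly all the mass of $g_T$, and hence nearly all the mass of $\tilde g_T$. So $\sum_\alpha|\tilde g_T(\alpha)-g_T(\alpha)|\to0$, which is the first claim.

For the second we use partial summation, as in \cite[Section 2]{PR}. Let $E(\rho)$ be the number of $\alpha\in E$ with $\langle\alpha,\Sigma^{-1}\alpha\rangle\le\rho$. Then
\[
\sum_{\alpha\in E}g_T(\alpha)=\int_0^\infty\frac{E(2Tx)}{2\pi T\sqrt{\det\Sigma}}\,e^{-x}\,dx.
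\]
If $E$ has density $d(E)$, the fraction is $O(1+x)$ and tends to $d(E)x$. So the integral tends to $d(E)$. By M\"obius inversion, the primitive vectors have density $1/\zeta(2)=6/\pi^2$ in the dilates of any ellipse centred at the origin. This gives the last claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} V. Baladi, J. Carrand, M. Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, arXiv:2209.00982.

\bibitem{BD} V. Baladi, M. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. 33 (2020), 381--449.

\bibitem{BSC} L. Bunimovich, Ya. Sinai, N. Chernov, \emph{Markov partitions for two-dimensional hyperbolic billiards}, Russian Math. Surveys 45 (1990), no. 3, 105--152.

\bibitem{Bu} J. Buzzi, \emph{The degree of Bowen factors and injective codings of diffeomorphisms}, J. Mod. Dyn. 16 (2020), 1--36.

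\bibitem{Ch91} N. Chernov, \emph{Topological entropy and periodic points of two-dimensional hyperbolic billiards}, Funct. Anal. Appl. 25 (1991), 39--45.

\bibitem{Ch01} N. Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e 2 (2001), 197--236.

\bibitem{CM} N. Chernov, R. Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{CD} V. Climenhaga, J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem{HM} M. Hairer, J. Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, Progr. Probab. 63, Birkh\"auser, 2011, 109--117.

\bibitem{KS} A. Katsuda, T. Sunada, \emph{Closed orbits in homology classes}, Publ. Math. IH\'ES 71 (1990), 5--32.

\bibitem{La} S. Lalley, \emph{Closed geodesics in homology classes on surfaces of variable negative curvature}, Duke Math. J. 58 (1989), 795--821.

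\bibitem{Mo} T. Morita, \emph{The symbolic representation of billiards without boundary condition}, Trans. Amer. Math. Soc. 325 (1991), 819--828.

\bibitem{Pa} R. Pavlov, \emph{On subshifts with slow forbidden word growth}, arXiv:1912.06315.

\bibitem{PR} Y. Petridis, M. Risager, \emph{Equidistribution of geodesics on homology classes and analogues for free groups}, Forum Math. 20 (2008), 783--815.

\bibitem{PS} R. Phillips, P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987), 287--297.

\bibitem{Po} M. Pollicott, \emph{Homology and closed geodesics in a compact negatively curved surface}, Amer. J. Math. 113 (1991), 379--385.

\bibitem{RE} J. Rousseau-Egele, \emph{Un th\'eor\`eme de la limite locale pour une classe de transformations dilatantes et monotones par morceaux}, Ann. Probab. 11 (1983), 772--788.

\bibitem{Sh} R. Sharp, \emph{A local limit theorem for closed geodesics and homology}, Trans. Amer. Math. Soc. 356 (2004), 4897--4908.

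\bibitem{St} L. Stojanov, \emph{An estimate from above of the number of periodic orbits for semi-dispersed billiards}, Comm. Math. Phys. 124 (1989), 217--227.

\bibitem{SV1} D. Sz\'asz, T. Varj\'u, \emph{Local limit theorem for the Lorentz process and its recurrence in the plane}, Ergodic Theory Dynam. Systems 24 (2004), 257--278.

\bibitem{SV2} D. Sz\'asz, T. Varj\'u, \emph{Limit laws and recurrence for the planar Lorentz process with infinite horizon}, J. Stat. Phys. 129 (2007), 59--80.

\end{thebibliography}

\end{document}
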